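\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\clos}{\operatorname{clos}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Operators intertwined with unitaries]{A short proof of the existence of hyperinvariant subspaces for operators intertwined with unitaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gamal' proved that a polynomially bounded or power bounded operator intertwined with an absolutely continuous unitary has nontrivial hyperinvariant subspaces, if a certain orbit of its adjoint decays fast enough. A short common proof of her two theorems is given. It consists of one radial limit and one mean value over the unit circle. The same computation, carried out in $L^2$, removes the restriction on the rate of decay. As a consequence, every non-scalar power bounded Hilbert space operator which is not of class $C_{00}$ has a nontrivial hyperinvariant subspace.
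\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $\cH$ and $\cK$ are complex separable Hilbert spaces, $\cL(\cH,\cK)$ is the space of bounded linear operators from $\cH$ to $\cK$, and $\cL(\cH)=\cL(\cH,\cH)$. The \emph{commutant} $\{T\}'$ of $T\in\cL(\cH)$ consists of the operators commuting with $T$. A closed subspace $\mathcal M$ is \emph{hyperinvariant} for $T$ if every member of $\{T\}'$ maps $\mathcal M$ into itself, and it is \emph{nontrivial} if $\{0\}\neq\mathcal M\neq\cH$. Passing to orthogonal complements, one sees that $T$ has such a subspace if and only if $T^*$ does.

Let $T$ be \emph{power bounded}, that is, $\sup_{n\ge0}\|T^n\|<\infty$. Then its stable subspace $\cH_{T,0}=\{x:\|T^nx\|\to0\}$ is hyperinvariant. One says that $T$ is of class $C_{0\cdot}$ if $\cH_{T,0}=\cH$, and of class $C_{1\cdot}$ if $\cH_{T,0}=\{0\}$. The classes $C_{\cdot0}$ and $C_{\cdot1}$ are defined in the same way through $T^*$, and $C_{ab}=C_{a\cdot}\cap C_{\cdot b}$. By a theorem of Sz.-Nagy and Foias, a non-scalar power bounded operator of class $C_{11}$ has a nontrivial hyperinvariant subspace (\cite[Theorem 6.20]{rr}, \cite[Sec.~II.5]{nfbk}). For weighted shifts of class $C_{10}$, Esterle \cite{est} found such subspaces by means of singular inner functions. Building on work of Esterle and Kellay, Gamal' \cite{g19} extended this method to operators intertwined with absolutely continuous (a.c.) unitaries.

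\subsection{Main results}

The main results of \cite{g19} are Theorems 4.7 and 4.9 (we follow the numbering of the arXiv version). Informally, they say the following.

\emph{Let $X$ have dense range and intertwine $T$ with an a.c.\ unitary operator, and let $\theta$ be a singular inner function. If a nonzero orbit $\{T^{*n}X^*g\}_{n\ge0}$ is absolutely summable against the Taylor coefficients of $1/\theta$, then some rotation of $\theta$ (or of a multiple of $\theta$), evaluated at $T^*$, has a nontrivial kernel.}

Both theorems are proved at full strength in Theorem~\ref{T:main}. The idea of rotating $\theta$, and the two vectors $u(\xi)$ and $v(\xi)$ whose difference lies in the kernel, are taken from \cite{g19}. The simplification concerns the two facts which have to be proved about these vectors.

The first fact is that they have the same image. For polynomially bounded operators, this is obtained in \cite{g19} from a theorem of Bercovici and Prunaru \cite{bp} (which depends on work of Bourgain), the functional model of a contraction, and a computation for the backward shift. Power bounded operators are treated there separately. Here both cases follow by letting $r\to1$ in one identity.

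The second fact is that $u(\xi)\neq v(\xi)$ for some $\xi$. In \cite{g19} this is proved by contradiction, using all Fourier coefficients of a family of functions and a lemma on rotations of singular measures. A comparison of constant terms is one step of that argument. We observe that a single such comparison is enough. The scheme of \cite{g19}, including the lemma on rotations, was used again in \cite{g26} for non-stable subnormal contractions. We know of no other proof of the two theorems.

The shorter argument also works when absolute summability is replaced by square summability (Theorem~\ref{T:l2}). By a result of Esterle, the latter condition can be met for \emph{every} orbit tending to zero. This leads to Theorem~\ref{T:c00}:

\emph{A non-scalar power bounded operator which is not of class $C_{00}$ has a nontrivial hyperinvariant subspace.}

To our knowledge this is new, even for invariant subspaces of contractions. In \cite[Sec.~2]{k26} that special case is derived conditionally, from a positive answer to an open question. A quasinilpotent operator without nontrivial hyperinvariant subspaces was recently announced in \cite{oai} (see also \cite{mt}). Such an operator is of class $C_{00}$.

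\subsection{Notations and auxiliary results}

We write $\DD$ for the open unit disc, $\TT$ for its boundary, and $m$ for the normalized Lebesgue measure on $\TT$. For a Borel set $\tau\subset\TT$, $U(\tau)$ is multiplication by the independent variable on $L^2(\tau,m)$. The algebra of power series with absolutely summable coefficients is denoted by $A^+(\TT)$. For $f$ analytic in $\DD$ and $z\in\clos\DD$, put $f_z(\lambda)=f(z\lambda)$, $\lambda\in\DD$. Singular inner functions $\theta$ are assumed to be nonconstant, so that $0<|\theta(0)|<1$. We always write
\[
\frac1{\theta(z)}=\sum_{n=0}^\infty a_nz^n,\qquad \theta(z)=\sum_{n=0}^\infty b_nz^n\qquad(z\in\DD).
\]

Two standard functional calculi are used. If $A$ is power bounded and $f\in A^+(\TT)$, then $f(A)=\sum_n\widehat f(n)A^n$, and $f\mapsto f(A)$ is a bounded homomorphism. In particular, for $z\in\DD$ the map $f\mapsto f_z(A)$ is a homomorphism defined on all functions analytic in $\DD$. An operator $A$ is \emph{a.c.\ polynomially bounded} if and only if the polynomial calculus for $A$ extends to a weak-$*$ continuous homomorphism on $H^\infty$ \cite[Theorem 23]{k16}. Then $A^*$ has the same property, and $f(A^*)=\widetilde f(A)^*$, where $\widetilde f(z)=\overline{f(\overline z)}$.

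Let $\xi\in\TT$. As $r\to1$, we have $f_{r\xi}\to f_\xi$ in norm for $f\in A^+(\TT)$, and boundedly in the weak-$*$ topology for $f\in H^\infty$. Hence, in either calculus,
\begin{equation}\label{E:abel}
f_{r\xi}(A)x_r\to f_\xi(A)x\ \text{ weakly, whenever }\|x_r-x\|\to0 .
\end{equation}
It follows that $f_\xi(A)$ commutes with $\{A\}'$. It also follows that $AY=YV$ implies $f_\xi(A)Y=Yf_\xi(V)$, if $V$ admits the same calculus.

\medskip

Sec.~2 contains the whole proof of the theorems of Gamal'. The extension is given in Sec.~3 and is not used in Sec.~2.

\section{Sufficient conditions for operators intertwined with a.c.\ unitaries}

Cases (i) and (ii) of the following theorem are Theorems 4.7 and 4.9 of \cite{g19}, respectively.

\begin{theorem}\label{T:main}
Let $T\in\cL(\cH)$ be power bounded, let $\tau\subset\TT$ be a Borel set of positive measure, and let $X\in\cL(\cH,L^2(\tau,m))$ have dense range and satisfy $XT=U(\tau)X$. Suppose that a singular inner function $\theta$ and a nonzero $g\in L^2(\tau,m)$ satisfy
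\begin{equation}\label{E:l1}
\sum_{n=0}^\infty|a_n|\,\|T^{*n}X^*g\|<\infty .
\end{equation}
Put $\psi=\theta\varphi$, where either
\begin{enumerate}[\upshape (i)]
\item $T$ is a.c.\ polynomially bounded and $\varphi=1$, or
\item $0\not\equiv\varphi\in A^+(\TT)$ and $\theta\varphi\in A^+(\TT)$.
\end{enumerate}
Then $\{0\}\neq\ker\psi_\xi(T^*)\neq\cH$ for all $\xi$ in a nonempty open subset of $\TT$. Consequently, $T$ has nontrivial hyperinvariant subspaces.
\end{theorem}

\begin{proof}
Set $A=T^*$, $V=U(\tau)^*$ and $h=X^*g$. Then $AX^*=X^*V$, and $h\neq0$ because $X^*$ is injective. For $\xi\in\TT$, the operator $\theta_\xi(V)$ is multiplication by $\theta(\xi\overline\zeta)$, so it is unitary. Put
\[
u(z)=\sum_{n=0}^\infty a_nz^nA^nh\quad(z\in\clos\DD),\qquad
v(\xi)=X^*\theta_\xi(V)^*g\quad(\xi\in\TT).
\]
By \eqref{E:l1}, $u$ is continuous on $\clos\DD$.

For $0<r<1$ we have $u(r\xi)=(1/\theta)_{r\xi}(A)h$, and so $\psi_{r\xi}(A)u(r\xi)=\varphi_{r\xi}(A)h$. Letting $r\to1$ and using \eqref{E:abel}, we obtain
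\[
\psi_\xi(A)u(\xi)=\varphi_\xi(A)h=X^*\varphi_\xi(V)\theta_\xi(V)\theta_\xi(V)^*g=\psi_\xi(A)v(\xi).
\]
Thus $u(\xi)-v(\xi)\in\ker\psi_\xi(A)$ for every $\xi\in\TT$.

The function
\[
(v(\xi),h)=\int_\tau\overline{\theta(\xi\overline\zeta)}\,g(\zeta)\overline{(Xh)(\zeta)}\dd m(\zeta)
\]
is the convolution of a bounded function with an integrable one. Hence it is continuous, and its mean value is $\overline{\theta(0)}(g,Xh)=\overline{\theta(0)}\|h\|^2$. The mean value of $u$ over $\TT$ is $h/\theta(0)$. Therefore,
\[
\int_\TT\bigl(u(\xi)-v(\xi),h\bigr)\dd m(\xi)=\frac{1-|\theta(0)|^2}{\theta(0)}\,\|h\|^2\neq0 .
\]
The integrand is continuous, so $u(\xi)\neq v(\xi)$ on a nonempty open set.

Finally, $\psi_\xi(A)h=X^*\psi_\xi(V)g\neq0$, because $\psi\neq0$ a.e.\ on $\TT$. So $\ker\psi_\xi(A)\neq\cH$. This kernel is hyperinvariant for $T^*$, and its orthogonal complement is hyperinvariant for $T$.
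\end{proof}

\section{Power bounded operators which are not of class $C_{00}$}

We first weaken \eqref{E:l1}. The auxiliary function $\varphi$ is no longer needed, because it suffices to define $\theta_\xi(T^*)^*$ on one vector, for almost every $\xi$.

\begin{theorem}\label{T:l2}
Let $T\in\cL(\cH)$ be power bounded, let $U\in\cL(\cK)$ be unitary, and let $X\in\cL(\cH,\cK)$ satisfy $XT=UX$. Suppose that $g\in\cK$, $X^*g\neq0$, $\theta$ is a singular inner function, and
\begin{equation}\label{E:l2}
\sum_{n=0}^\infty|a_n|^2\,\|T^{*n}X^*g\|^2<\infty .
\end{equation}
Then $T$ has a nontrivial hyperinvariant subspace. If $T$ is a.c.\ polynomially bounded, then $\ker\theta_\xi(T^*)\neq\{0\}$ for all $\xi$ in a set of positive measure.
\end{theorem}

\begin{proof}
Again set $A=T^*$, $V=U^*$ and $h=X^*g$. For $z\in\DD$ put
\begin{align*}
w(z)&=(1/\theta)_z(A)h-X^*\theta_z(V)^*g
=\sum_{n=0}^\infty a_nz^nA^nh-\sum_{n=0}^\infty\overline{b_n}\,\overline z^{\,n}X^*U^ng,\\
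y(z)&=\theta_z(A)^*h=\sum_{n=0}^\infty\overline{b_n}\,\overline z^{\,n}T^nh,\\
d(z)&=\bigl(I-\theta_z(V)\theta_z(V)^*\bigr)g .
\end{align*}
Since $\theta_z(A)X^*=X^*\theta_z(V)$, we have
\begin{equation}\label{E:id}
\theta_z(A)w(z)=X^*d(z)\qquad(z\in\DD).
\end{equation}

The norms of the coefficients in the three series are square summable, by \eqref{E:l2}, the equality $\sum_n|b_n|^2=1$, and the power boundedness of $T$. By Parseval's identity, $w(r\xi)$ and $y(r\xi)$ converge in $L^2(\TT,m;\cH)$ as $r\to1$. Denote the limits by $w(\xi)$ and $y(\xi)$. We have
\[
\int_\TT w(\xi)\dd m(\xi)=\frac{1-|\theta(0)|^2}{\theta(0)}\,h\neq0,
\]
so $w(\xi)\neq0$ on a set of positive measure. The function $(h,y(\xi))=\sum_nb_n(A^nh,h)\xi^n$ belongs to $H^2$ and has the constant term $\theta(0)\|h\|^2\neq0$. Hence $y(\xi)\neq0$ almost everywhere.

By the spectral theorem, $0\le I-\theta_z(V)\theta_z(V)^*\le I$. Therefore, $\|d(z)\|^2\le(d(z),g)=\|g\|^2-\|\theta_z(V)^*g\|^2$, and Parseval's identity gives
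\[
\int_\TT\|d(r\xi)\|^2\dd m(\xi)\le\Bigl(1-\sum_{n=0}^\infty|b_n|^2r^{2n}\Bigr)\|g\|^2\to0\qquad(r\to1).
\]

Choose $r_k\to1$ along which these three $L^2$-limits are also limits almost everywhere. Then, for all $\xi$ in a set of positive measure,
\[
w(r_k\xi)\to w(\xi)\neq0,\qquad y(r_k\xi)\to y(\xi)\neq0,\qquad d(r_k\xi)\to0
\]
in norm. Fix such a $\xi$. For every $C\in\{A\}'$ and $z\in\DD$, \eqref{E:id} gives
\[
(Cw(z),y(z))=(C\theta_z(A)w(z),h)=(CX^*d(z),h).
\]
Taking $z=r_k\xi$ and letting $k\to\infty$, we obtain $(Cw(\xi),y(\xi))=0$. Thus the subspace $\clos\{Cw(\xi):C\in\{A\}'\}$, which is hyperinvariant for $A$, contains $w(\xi)$ and is orthogonal to $y(\xi)$. Its orthogonal complement is a nontrivial hyperinvariant subspace for $T$.

If $T$ is a.c.\ polynomially bounded, then \eqref{E:abel} and \eqref{E:id} yield $\theta_\xi(A)w(\xi)=0$.
\end{proof}

The next lemma is a form of a result of Esterle \cite[Lemma 5.6 and Theorem 5.7]{est}. We include a proof, by the usual Cantor-type construction, to keep the paper self-contained.

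\begin{lemma}[\cite{est}]\label{L:est}
Suppose that $\varepsilon_n\ge0$ and $\varepsilon_n\to0$. Then there exists a singular inner function $\theta$ such that $\sum_{n=0}^\infty|a_n|^2\varepsilon_n^2<\infty$.
\end{lemma}

\begin{proof}
For $f$ analytic in $\DD$ and a probability measure $\mu$ on $\TT$, put
\[
\|f\|_\varepsilon=\Bigl(\sum_{n=0}^\infty|\widehat f(n)|^2\varepsilon_n^2\Bigr)^{1/2},\qquad
F_\mu(z)=\exp\int_\TT\frac{\zeta+z}{\zeta-z}\dd\mu(\zeta).
\]
Weak-$*$ convergence of measures implies locally uniform convergence of the functions $F_\mu$, and hence convergence of each Taylor coefficient.

We construct sets $\TT=E_0\supset E_1\supset\cdots$, each a finite union of nonoverlapping closed arcs, such that $m(E_k)=2^{-k}$ and the measures $\mu_k=2^km|_{E_k}$ satisfy
\begin{equation}\label{E:step}
\|F_{\mu_{k+1}}-F_{\mu_k}\|_\varepsilon\le2^{-k}.
\end{equation}
Given $E_k$, divide each of its arcs into $N$ equal parts and keep the first closed half of each part. Denote the resulting set by $G_N$, and put $\nu_N=2^{k+1}m|_{G_N}$. Then $\nu_N\to\mu_k$ weak-$*$ as $N\to\infty$. Also $|F_{\nu_N}|\le\exp(2^{k+1})$, because $\log|F_{\nu_N}|$ is the Poisson integral of $\nu_N$, and likewise $|F_{\mu_k}|\le\exp(2^k)$. So the functions $F_{\nu_N}-F_{\mu_k}$ are bounded in $H^2$ and tend to $0$ coefficientwise. Since $\varepsilon_n\to0$, it follows that $\|F_{\nu_N}-F_{\mu_k}\|_\varepsilon\to0$. Take $E_{k+1}=G_N$ with $N$ so large that \eqref{E:step} holds.

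Let $\mu$ be the weak-$*$ limit of a subsequence of $\{\mu_k\}$. It is a probability measure carried by the null set $\bigcap_kE_k$. Therefore, $\theta=1/F_\mu$ is a singular inner function. By \eqref{E:step} and Fatou's lemma, $\|1/\theta\|_\varepsilon\le\|F_{\mu_0}\|_\varepsilon+2<\infty$.
\end{proof}

\begin{theorem}\label{T:c00}
Suppose that a power bounded operator $T\in\cL(\cH)$ is not of class $C_{00}$ and is not a scalar multiple of the identity. Then $T$ has a nontrivial hyperinvariant subspace. If, in addition, $T$ is a.c.\ polynomially bounded and of class $C_{\cdot0}$, then there exists a singular inner function $\vartheta$ such that $\clos\vartheta(T)\cH\neq\cH$.
\end{theorem}

\begin{proof}
Assume first that $T$ is of class $C_{\cdot0}$. Then $T$ is not of class $C_{0\cdot}$. We use the classical construction of the unitary asymptote \cite{k89}. Fix a Banach limit $\operatorname{Lim}$. On the Hilbert space generated by the semi-inner product $\operatorname{Lim}_n(T^nx,T^nx')$, the operator $T$ induces an isometry. Let $U\in\cL(\cK)$ be a unitary extension of this isometry, and let $X\in\cL(\cH,\cK)$ be the natural map. Then $XT=UX$ and $\|Xx\|\ge\inf_n\|T^nx\|$. Since $T$ is power bounded, this infimum is positive for $x\notin\cH_{T,0}$. Hence $X\neq0$.

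Take $g\in\cK$ with $X^*g\neq0$. Lemma~\ref{L:est}, applied to $\varepsilon_n=\|T^{*n}X^*g\|\to0$, provides a function $\theta$ satisfying \eqref{E:l2}. Both conclusions now follow from Theorem~\ref{T:l2}, the second one with $\vartheta=\widetilde{\theta_\xi}$ for a suitable $\xi$.

If $T$ is of class $C_{0\cdot}$, apply the above to $T^*$. In the remaining case, $\cH_{T,0}\neq\cH$ and $\cH_{T^*,0}\neq\cH$. If one of these subspaces is nonzero, it is a nontrivial hyperinvariant subspace for $T$ or for $T^*$. If both are zero, then $T$ is of class $C_{11}$, and the theorem of Sz.-Nagy and Foias quoted in the Introduction applies.
\end{proof}

\end{document}
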